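\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thm}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cs}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[A non-perturbative matrix model for super volumes]{A non-perturbative matrix model for the moduli space of super Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the double scaling limit proposed by Stanford and Witten as the matrix model of JT supergravity exists, at every positive value of the coupling. It is the determinantal point process of an explicit Hilbert space of entire functions, and it does not depend on the potentials used to approach it. Its cumulants satisfy an exact form of topological recursion. Their asymptotic expansion is given, to all orders, by the volumes of moduli spaces of super Riemann surfaces, with Ramond punctures included. We also prove the predicted ramp and plateau of its spectral form factor. The same construction, with a wall in the forbidden region, realises Mirzakhani's volumes as the expansion of a point process.
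\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mirzakhani \cite{Mir} found a recursion for the Weil-Petersson volumes $V^{WP}_{g,n}(L_1,\dots,L_n)$, and Eynard and Orantin \cite{EO} recognised it as the topological recursion of a spectral curve. Saad, Shenker and Stanford \cite{SSS} concluded that JT gravity should be the theory of a random Hamiltonian. Stanford and Witten \cite{SW} extended this picture to super Riemann surfaces, where the density of states is
\begin{equation}\label{density}
\rho(E)=\frac{\cosh(2\pi\sqrt E)}{2\pi\hbar\sqrt E},\qquad E>0.
\end{equation}
Norbury \cite{Nor} proved their recursion for the super volumes, in the form
\[
V^\Theta_{g,n}(L_1,\dots,L_n)=\int_{\overline{\mathcal M}_{g,n}}\Theta_{g,n}\exp\Big(2\pi^2\kappa_1+\frac12\sum L_i^2\psi_i\Big).
\]
Alexandrov and Norbury \cite{AN} extended it to the volumes $V^{(m)}_{g,n}$ with $m$ additional Ramond punctures. Here $m$ is even and $V^{(0)}_{g,n}=V^\Theta_{g,n}$.

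These results are identities between formal series in $\hbar$, and the series diverge; see \cite{GPRS,HLX} for their growth. They do not produce a random Hamiltonian. The density \eqref{density} has infinite mass, so the Hamiltonian has to come from a \emph{double scaling limit}, in which the size $N$ of the matrix tends to infinity, the potential changes with $N$, and $\hbar$ stays fixed. Such limits have been established at critical points of finite order, where they are described by Painlev\'e type equations \cite{BI,CV}. The density \eqref{density} involves all orders at once. Johnson \cite{Joh1,Joh2} proposed to define the theory by a string equation of infinite order, and studied its truncations numerically. As far as we know, the existence of the limit has not been proven. In this paper we prove it, identify the limit, and recover the volumes from it.

Fix $\nu>-1$ and consider the probability measure
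\begin{equation}\label{ensemble}
\mathrm{const}\cdot\prod_{i<j}(E_i-E_j)^2\prod_{i=1}^Ne^{-V_N(E_i)}E_i^\nu\,dE_i,\qquad E_i>0.
\end{equation}
For an integer $\nu$, this is the law of the spectrum of $MM^*$, where the supercharge $M$ is a complex $N\times(N+\nu)$ matrix with weight $\exp(-\Tr V_N(MM^*))$. We call $(V_N)$ a \emph{double scaling sequence} if its equilibrium measures, normalised to have mass $N$, are supported on intervals $[0,R_N]$, converge to $\rho\,dE$, and satisfy a regularity condition on intervals of length at most one. See Definition~\ref{def:seq}. No analyticity or rate of convergence is required, and there are such sequences of polynomials.

Let $H^2$ be the Hardy space of the half plane $\Re z>0$, and define
\begin{equation}\label{space}
\ch=\Big\{F\text{ entire}\ \Big|\ z^{\nu+\frac12}F(-z^2)\exp\Big(-\frac{\sin2\pi z}{2\pi\hbar}\Big)\in H^2\Big\}.
\end{equation}

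\begin{theorem}\label{th:limit}
For all $\hbar>0$ and $\nu>-1$, the space $\ch$ is a closed subspace of $L^2(\br_+,E^\nu dE)$ with a reproducing kernel $K$. For every double scaling sequence, the correlation kernels of \eqref{ensemble} with respect to $E^\nu dE$ converge locally uniformly to $K$. In particular the spectra converge in law to the determinantal point process with kernel $K$.
\end{theorem}

Let $E_1<E_2<\cdots$ be the points of the limit process, put $Z(\beta)=\sum_ie^{-\beta E_i}$, and write $\langle\,\cdot\,\rangle_c$ for joint cumulants. For a polynomial $V$ in $n$ variables, put
\[
\mathcal T\{V\}=\int_{\br_+^n}V(L_1,\dots,L_n)\prod_{i=1}^n\frac{e^{-L_i^2/4\beta_i}}{2\sqrt{\pi\beta_i}}\,L_i\,dL_i .
\]

\begin{theorem}\label{th:genus}
For $\beta_1,\dots,\beta_n>0$ there is an asymptotic expansion, to all orders as $\hbar\to0$,
\begin{align*}
\langle Z(\beta_1)\cdots Z(\beta_n)\rangle_c\sim{}&\delta_{n,1}\Big(\frac{e^{\pi^2/\beta_1}}{2\hbar\sqrt{\pi\beta_1}}-\frac\nu2\Big)+\delta_{n,2}\frac{\sqrt{\beta_1\beta_2}}{2\pi(\beta_1+\beta_2)}\\
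&+\sum_{2g-2+n+m>0}(-\hbar)^{2g-2+n+m}\frac{(i\nu)^m}{m!}\,\mathcal T\{V^{(m)}_{g,n}\}.
\end{align*}
For $\nu=0$ the last sum is $\sum_g(-\hbar)^{2g-2+n}\mathcal T\{V^\Theta_{g,n}\}$.
\end{theorem}

The relation between $\nu$ and Ramond punctures was predicted in \cite{SW}, and is developed perturbatively in \cite{Joh3}.

Theorem~\ref{th:genus} follows from an identity that holds at each fixed $\hbar$. Define
\begin{gather}
\widehat Z(\beta)=Z(\beta)-\int_0^\infty e^{-\beta E}\rho(E)\,dE+\frac\nu2,\nonumber\\
W_n(z_1,\dots,z_n)=\int_{\br_+^n}\langle\widehat Z(\beta_1)\cdots\widehat Z(\beta_n)\rangle_c\prod_{i=1}^n2z_ie^{-\beta_iz_i^2}d\beta_i,\label{Wdef}
\end{gather}
and $\omega_n=W_n-\delta_{n,2}(z_1+z_2)^{-2}$. Put $J=\{2,\dots,n\}$ and $b_j^\pm=(z\pm z_j)^{-2}$, and set
\begin{align}\label{Sdef}
\cs_n(z,z_J)={}&\omega_{n+1}(z,z,z_J)+\sum_{I\sqcup I'=J}\omega_{|I|+1}(z,z_I)\,\omega_{|I'|+1}(z,z_{I'})\\
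&+\sum_{j\in J}(b_j^++b_j^-)\,\omega_{n-1}(z,z_{J\setminus j})+\delta_{n,1}\frac{1-4\nu^2}{4z^2}.\nonumber
\end{align}

\begin{theorem}\label{th:exact}
Let $\hbar>0$. The integral \eqref{Wdef} converges for $z_i>0$ and extends holomorphically to $\Re z_i>0$. For $0<\epsilon<\min(\frac14,\Re z_1,\dots,\Re z_n)$,
\[
\omega_n(z_1,z_J)=-\frac{\hbar}{2\pi i}\int_{\epsilon-i\infty}^{\epsilon+i\infty}\frac{z\,\cs_n(z,z_J)}{(z_1^2-z^2)\cos2\pi z}\,dz .
\]
\end{theorem}

Order by order in $\hbar$ the integral becomes a residue at $z=0$, and one obtains the Laplace transform of the Stanford-Witten recursion.

The discreteness of the spectrum is seen at times of order $1/\hbar$. Put $\rho_0=\hbar\rho$. The next theorem proves the ramp and plateau formula predicted for double scaled models in \cite{SSS,BKY,SSYY}.

\begin{theorem}\label{th:plateau}
For $\beta>0$ and $t\in\br$,
\[
\lim_{\hbar\to0}\hbar\,\big\langle Z(\beta+it/\hbar)\,Z(\beta-it/\hbar)\big\rangle_c=\int_0^\infty e^{-2\beta E}\min\Big(\rho_0(E),\frac{|t|}{2\pi}\Big)dE .
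\]
\end{theorem}

For ordinary Riemann surfaces the density is $\sinh(2\pi\sqrt E)/4\pi^2\hbar$, and the model is unstable on the negative axis \cite{SSS}. As in the completions considered by Johnson \cite{Joh1}, we confine the eigenvalues by a wall.

\begin{theorem}\label{th:bosonic}
Let $0<a<\frac12$, $\nu=0$ and $\rho(E)=\sinh(2\pi\sqrt E)/4\pi^2\hbar$, and let the eigenvalues in \eqref{ensemble} range over $[-a^2,\infty)$. Then Theorems~\ref{th:limit} and \ref{th:plateau} hold, with $\ch\subset L^2([-a^2,\infty))$ defined by \eqref{space2} below, and
\begin{align*}
\langle Z(\beta_1)\cdots Z(\beta_n)\rangle_c\sim{}&\delta_{n,1}\frac{e^{\pi^2/\beta_1}}{4\sqrt\pi\,\hbar\,\beta_1^{3/2}}+\delta_{n,2}\frac{\sqrt{\beta_1\beta_2}}{2\pi(\beta_1+\beta_2)}\\
&+\sum_{2g-2+n>0}\hbar^{2g-2+n}\,\mathcal T\{V^{WP}_{g,n}\}.
\end{align*}
\end{theorem}

The process in Theorem~\ref{th:bosonic} depends on $a$, although its expansion does not. The super case involves no such choice.

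The proofs use several established ideas. Lubinsky \cite{Lub} introduced Hilbert spaces of entire functions into the study of random matrix limits, and \eqref{space} is a weighted Toeplitz kernel of the kind studied in \cite{MP}. We discretise potentials as in Totik \cite{Tot}, and prove completeness by a device from de Branges's ordering theorem \cite{dB}. Cumulants are bounded by commutators as in \cite{Sos2,BD}. Iterating loop equations to obtain an expansion goes back to \cite{APS,BG}. The point here is to obtain estimates that are uniform in $N$ at fixed $\hbar$, when the support is unbounded in the limit and the density grows exponentially.

\medskip

\emph{Outline:} Section~\ref{sec:space} defines the ensembles and the limit space. Section~\ref{sec:limit} proves Theorem~\ref{th:limit}. Section~\ref{sec:cum} bounds the cumulants. These bounds are used in Section~\ref{sec:TR} to prove Theorem~\ref{th:exact} and then Theorem~\ref{th:genus}. Section~\ref{sec:sff} proves Theorem~\ref{th:plateau}. Theorem~\ref{th:bosonic} is proven in parallel throughout.

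\section{Matrix ensembles and entire functions}\label{sec:space}

\subsection{Notation}
We treat two cases together:
\begin{itemize}
\item[(S)] $h(z)=\cos2\pi z$, \ $a=0$, \ $\nu>-1$, \ $b=\frac14$;
\item[(B)] $h(z)=-\frac{z}{2\pi}\sin2\pi z$, \ $0<a<\frac12$, \ $\nu=0$, \ $b=\frac12$.
\end{itemize}
In both cases $h$ has no zeros in $0<\Re z<b$, and $1/h$ decays exponentially along vertical lines in this strip. Put $\ci=[-a^2,\infty)$ and $d\lambda=E^\nu dE$ on $\ci$, and let
\[
d\mu=\rho\,dE=\frac{h(i\sqrt E)}{2\pi\hbar\sqrt E}\,dE\quad\text{on }(0,\infty),\qquad\varphi(z)=\frac1\hbar\int_0^zh .
\]
The variables $\zeta$ and $z$ are always related by $\zeta=-z^2$ with $\Re z\ge0$. The function $U(\zeta)=\Re\varphi(z)$ vanishes on $[0,\infty)$ and is negative on $[-a^2,0)$. For $x>0$ we have $\varphi(\pm ix)=\pm i\pi\mu([0,x^2])$. It follows that, for $T>0$,
\begin{equation}\label{hol}
\varphi(z)-\int_0^T\log(z^2+t)\,d\mu(t)\quad\text{is holomorphic in }\zeta\in\bc\setminus[T,\infty),
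\end{equation}
since this function is continuous across $[0,T)$.

The complement of $\ci$ corresponds to $\cd=\{\Re z>0\}\setminus[0,a]$. On $\cd$ put
\[
\delta(z)=\dist(z,\partial\cd),\qquad\tau(z)=2+|z|+1/\delta(z).
\]
Factorising $z^2+E$ gives
\begin{equation}\label{dist}
|z|\,\delta(z)\le\dist(\zeta,\ci)\le3|z|\,\delta(z).
\end{equation}
We call a function on $\cd$ \emph{tempered} if it is bounded by a power of $\tau$. The letters $C$ and $c$ denote positive constants that do not depend on $N$.

\begin{lemma}\label{submean}
A family of holomorphic functions on an open subset of $\bc$ which locally satisfies a bound $C|\Im\zeta|^{-C}$ is locally bounded. A tempered entire function of $\zeta$ is a polynomial.
\end{lemma}

\begin{proof}
Apply the sub-mean value inequality to the logarithm of the modulus, and use that $\log|\Im\zeta|$ is locally integrable. For the second statement use discs of radius one and \eqref{dist}, which give polynomial growth.
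\end{proof}

\subsection{Double scaling sequences}

\begin{definition}\label{def:seq}
Let $V_N:\ci\to(-\infty,\infty]$ be measurable functions for which \eqref{ensemble} is normalisable on $\ci^N$. They form a \emph{double scaling sequence} if there are measures $\mu_N$ of mass $N$ with support $[0,R_N]$, and with potentials $U_N(\zeta)=\int\log|\zeta-t|\,d\mu_N(t)$, such that the following hold after adding a constant to each $V_N$.
\begin{enumerate}
\item[(i)] $V_N\ge2U_N$ on $\ci$, with equality on $[0,R_N]$.
\item[(ii)] $\mu_N\to\mu$ vaguely. In case (B), also $V_N-2U_N\to-2U$ uniformly on $[-a^2,0]$.
\item[(iii)] There is a constant $C_0$ such that adjacent subintervals of $[0,R_N]$ of equal length at most $1$ have masses within a factor $C_0$ of each other, and subintervals of length $1$ have mass at least $1/C_0$.
\end{enumerate}
\end{definition}

Condition (i) is the variational characterisation of the equilibrium measure. By (ii), $R_N\to\infty$. We always take $N$ large, and in particular $R_N\ge1$. By repeated bisection, the doubling condition in (iii) gives the standard estimate
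\begin{equation}\label{doubling}
C^{-1}\Big(\frac{|I|}{|I'|}\Big)^{1/\alpha}\le\frac{\mu_N(I)}{\mu_N(I')}\le C\Big(\frac{|I|}{|I'|}\Big)^{\alpha}
\end{equation}
for intervals $I\subset I'\subset[0,R_N]$ of bounded length. Here $C$ and $\alpha>0$ depend only on $C_0$ and the bound on the length. In particular $U_N$ is continuous.

\subsubsection{The truncated sequence}\label{truncated}
Choose $R_N$ with $\mu([0,R_N])=N$ and let $\mu_N=\mu|_{[0,R_N]}$. Put $V_N=2(U_N-U)$ on $[-a^2,R_N]$ and $V_N=\infty$ beyond $R_N$. The density $\rho$ is $E^{\mp1/2}$ times a function with bounded logarithmic derivative. Hence (iii) holds, and for any $\hbar_0$ one constant $C_0$ serves for all $\hbar\le\hbar_0$. By \eqref{hol}, $V_N$ extends holomorphically to $\bc\setminus[R_N,\infty)$.

\subsubsection{Polynomial potentials}
In case (S), let $h_N(E)$ be a Taylor polynomial of $\cosh2\pi\sqrt E$ whose degree tends to infinity with $N$, at any rate. Put
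\[
d\mu_N=\frac{h_N(E)}{2\pi\hbar\sqrt E}\sqrt{1-E/R_N}\,dE,
\]
with $R_N$ chosen to make the mass $N$. Then $2U_N$ agrees on $[0,R_N]$ with a polynomial $V_N$, and $(V_N-2U_N)'=\hbar^{-1}h_N\sqrt{1/R_N-1/E}$ is positive for $E>R_N$. This gives (i), and (ii) is clear. Condition (iii) follows from $0\le h_N'\le2\pi^2h_N$ and $h_N\ge1+2\pi^2E$.

\subsection{The limit space}
In both cases define
\begin{equation}\label{space2}
\ch=\{F\text{ entire}\mid\Phi_F\in H^2\},\qquad\Phi_F(z)=z^{\nu+\frac12}F(-z^2)e^{-\varphi(z)}.
\end{equation}
We use the norm $\|\Phi\|^2=\int_\br|\Phi(ix)|^2dx$ on $H^2$, and the classical inequalities
\begin{equation}\label{hardy}
|\Phi(z)|^2\le\frac{\|\Phi\|^2}{4\pi\Re z},\qquad\int_0^\infty|\Phi(t)|^2dt\le\|\Phi\|^2 .
\end{equation}
Since $\varphi$ is imaginary on the imaginary axis, $\|\Phi_F\|^2=\int_0^\infty|F|^2d\lambda$. By \eqref{hardy} and Lemma~\ref{submean}, this norm controls $F$ uniformly on compact subsets of $\bc$. Hence $\ch$ is closed in $L^2(\ci,\lambda)$ and has a reproducing kernel $K$. The kernel is real on $\ci\times\ci$, because $\ch$ is preserved by $F\mapsto\overline{F(\bar\zeta)}$. As the kernel of a locally trace class projection, it defines a determinantal point process \cite{Sos1}.

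The ensemble \eqref{ensemble} is likewise determinantal. Its kernel $K_N$ is that of the projection of $L^2(\ci,\lambda)$ onto
\[
\ch_N=\{Pe^{-V_N/2}\mid\deg P<N\}.
\]

\section{The double scaling limit}\label{sec:limit}

We show that limits of bounded sequences in $\ch_N$ lie in $\ch$, and that a dense subset of $\ch$ consists of strong limits of such sequences. Put
\[
\varphi_N(z)=\int\log(z^2+t)\,d\mu_N(t),
\]
so that $\Re\varphi_N(z)=U_N(\zeta)$.

\subsection{Upper bounds}

\begin{lemma}\label{upper}
If $\deg P\le N$ and $z\in\cd$, then
\begin{equation}\label{pointwise}
|P(\zeta)|^2e^{-2U_N(\zeta)}\le\tau(z)^C\int_0^{R_N}|P|^2e^{-V_N}\frac{d\lambda}{(1+E)^2},
\end{equation}
where $C$ depends only on $\nu$. Moreover, let $P_Ne^{-V_N/2}\in\ch_N$ be a bounded sequence. Then there is $F\in\ch$ such that, along a subsequence,
\begin{itemize}
\item $P_N(\zeta)e^{-\varphi_N(z)}\to F(\zeta)e^{-\varphi(z)}$ locally uniformly on $\Re z\ge0$;
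\item $P_Ne^{-V_N/2}\to F$ locally uniformly on $\ci$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $R=R_N$. Since $\mu_N$ has mass $N$, the function $f=Pe^{-\varphi_N}$ is single valued, holomorphic and bounded on the complement of $[0,R]$ in the Riemann sphere. This domain is mapped conformally onto the right half plane by $u=(z^{-2}+R^{-1})^{-1/2}$. Hence
\[
\Phi(u)=u^{\nu+\frac12}\big(1+u/\sqrt R\big)^{-\nu-2}f
\]
lies in $H^2$. On the boundary $|u|^2=E/(1-E/R)$, and a change of variables gives
\[
\|\Phi\|^2=\int_0^R|P|^2e^{-V_N}d\lambda .
\]
Also $|1+u|^2\ge1+E$ on the boundary, so $\|\Phi/(1+u)^2\|^2$ is at most the integral in \eqref{pointwise}. We have $\Re(1/u)\ge\Re(1/z)$ and $|1/u|\le1+1/|z|$. Thus $|u|$ and $1/\Re u$ are bounded by fixed powers of $\tau(z)$, and \eqref{pointwise} follows from \eqref{hardy}.

For a bounded sequence, a subsequence of the corresponding functions $\Phi_N$ converges locally uniformly in the open half plane to some $\Phi\in H^2$. Since $u\to z$ as $R\to\infty$, we get $f_N\to f:=z^{-\nu-1/2}\Phi$ there.

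Fix $T>0$. Let $\varphi_{N,T}$ and $\varphi_T$ be the integrals of $\log(z^2+t)$ over $[0,T]$ against $\mu_N$ and $\mu$. By (ii) and \eqref{doubling}, $\mu_N(I)\le C_T|I|^\alpha$ for $I\subset[0,T]$. Hence $\varphi_{N,T}\to\varphi_T$ locally uniformly on $\Re z\ge0$. The functions $f_Ne^{\varphi_{N,T}}$ are holomorphic in the disc $|\zeta|<T$. They are locally bounded there by \eqref{pointwise} and Lemma~\ref{submean}, so they converge locally uniformly by Vitali's theorem. By \eqref{hol}, $F=fe^\varphi$ is holomorphic in this disc. As $T$ is arbitrary, $F$ is entire, $\Phi_F=\Phi$, and the first convergence holds. The second follows from it by (i) and (ii).
\end{proof}

\subsection{Discretisation}
Divide $[0,R_N]$ into consecutive intervals $I_1,\dots,I_N$ of $\mu_N$-mass one. Their lengths are bounded, by (iii). Let $t_j=\int_{I_j}t\,d\mu_N$. For $S\subset\{1,\dots,N\}$ put
\[
Q_{N,S}(\zeta)=\prod_{j\notin S}(t_j-\zeta),\qquad Q_N=Q_{N,\varnothing}.
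\]

\begin{lemma}\label{discrete}
For all $\zeta\in\bc$, with constants depending only on $C_0$,
\begin{align}
|Q_{N,S}(\zeta)|e^{-U_N(\zeta)}&\le C^{|S|+1}\prod_{j\in S}\big(|I_j|+|\zeta-t_j|\big)^{-1},\label{Qup}\\
|Q_N(\zeta)|e^{-U_N(\zeta)}&\ge c\min\big(1,\dist(\zeta,\br_+)\big)^C.\label{Qlow}
\end{align}
\end{lemma}

\begin{proof}
Put $\ell_j(\zeta)=\log|\zeta-t_j|-\int_{I_j}\log|\zeta-t|\,d\mu_N$ and $d_j=\dist(\zeta,I_j)$. By \eqref{doubling},
\begin{equation}\label{cell}
\int_{I_j}\log|\zeta-t|\,d\mu_N\ge\log\big(|I_j|+|\zeta-t_j|\big)-C,
\end{equation}
so each $\ell_j$ is at most $C$. Taylor's formula at the barycentre $t_j$ gives $|\ell_j|\le|I_j|^2/d_j^2$. Since the lengths are bounded, the sum of $|\ell_j|$ over the indices with $d_j\ge1$ is bounded. For the other indices, $|\ell_j|\le\int_{I_j}|\zeta-t|^{-1}dt$. Summing gives \eqref{Qlow}.

Now let $\zeta\in I_p$. We claim that $\sum_j\max(\ell_j,0)\le C$. Only the indices with $|j-p|\ge2$ and $d_j<1$ remain to be treated, and we consider $j=p+r$ with $r\ge2$, the other side being the same. Let $J_r$ be the interval from $\zeta$ to the right end of $I_{p+r}$. Then $r\le\mu_N(J_r)\le r+1$ and $d_{p+r}=|J_{r-1}|$. In a block $2^s\le r<2^{s+1}$, the estimate \eqref{doubling} shows that all the lengths $|J_{r-1}|$ and $|J_r|$ are comparable, and that $|I_{p+r}|\le C2^{-\alpha s}|J_r|$. The sum of $|I_{p+r}|^2/d_{p+r}^2$ over the block is therefore at most $C2^{-\alpha s}$. This proves the claim.

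Thus $\sum_{j\notin S}\ell_j\le C$ on $[0,R_N]$. This sum is harmonic off $[0,R_N]$ and vanishes at infinity, so the bound holds on $\bc$. Together with \eqref{cell} for $j\in S$, it gives \eqref{Qup}.
\end{proof}

\subsection{Completeness}
Let $k\ge1$ be the least integer with $2k>\nu+1$, and put $S_j=\{1,\dots,k-1,j\}$ for $j\ge k$. For fixed $j$, the interval $I_j$ and the point $t_j$ converge as $N\to\infty$ to the corresponding objects for $\mu$. In this subsection $t_j$ denotes the limit. By \eqref{Qup} and (i),
\begin{equation}\label{dominated}
|Q_{N,S_j}|e^{-V_N/2}\le C_j(1+|E|)^{-k},
\end{equation}
and the right hand side is in $L^2(\lambda)$.

Apply Lemma~\ref{upper} to $Q_{N,S_k}$ and restore the $k$ missing factors. Along a subsequence, $Q_Ne^{-\varphi_N}\to Qe^{-\varphi}$ for an entire function $Q$. The function $|Q|e^{-U}$ is bounded and satisfies the lower bound \eqref{Qlow}. By Hurwitz's theorem, the zeros of $Q$ are the points $t_j$, and they are simple. Put
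\[
A(\zeta)=\frac{Q(\zeta)}{\prod_{j<k}(t_j-\zeta)},\qquad A_j(\zeta)=\frac{A(\zeta)}{t_j-\zeta}\quad(j\ge k).
\]
Then $A_j\in\ch$ by Lemma~\ref{upper}. By \eqref{dominated},
\begin{equation}\label{strong}
Q_{N,S_j}e^{-V_N/2}\to A_j\quad\text{locally uniformly on $\ci$ and in }L^2(\lambda).
\end{equation}

\begin{proposition}\label{complete}
The functions $A_j$, $j\ge k$, span a dense subspace of $\ch$.
\end{proposition}

\begin{proof}
Let $F\in\ch$ be orthogonal to every $A_j$, and define
\[
\Psi(\zeta)=\frac1{A(\zeta)}\int_\ci\frac{F(E)A(\zeta)-A(E)F(\zeta)}{E-\zeta}\,\overline{F(E)}\,d\lambda(E).
\]
The integral is entire in $\zeta$, since $A/(1+|E|)\in L^2(\lambda)$. At $\zeta=t_j$ with $j\ge k$ it equals $F(t_j)\int A_j\overline F\,d\lambda=0$. So $\Psi$ is entire. For $\zeta\notin\ci$,
\begin{equation}\label{Psi}
\Psi(\zeta)=\int\frac{|F|^2\,d\lambda}{E-\zeta}-\frac{F(\zeta)}{A(\zeta)}\int\frac{A\overline F\,d\lambda}{E-\zeta}.
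\end{equation}
By \eqref{hardy} and \eqref{Qlow}, this is tempered. Hence $\Psi$ is a polynomial.

Take $\zeta=-t^2$ with $t\ge2$, and put $\sigma=\nu+2-2k\in[-1,1)$. For large $E$ we have $|A|^2E^\nu\le CE^\sigma$. The Cauchy-Schwarz inequality and \eqref{Qlow} give
\[
\Big|\int\frac{A\overline F\,d\lambda}{E+t^2}\Big|\le Ct^{\sigma-1}\sqrt{\log t},\qquad\Big|\frac{F(-t^2)}{A(-t^2)}\Big|\le Ct^{-\sigma-\frac12}|\Phi_F(t)|.
\]
So the second term in \eqref{Psi} is at most $Ct^{-2}|\Phi_F(t)|\sqrt{t\log t}$ in absolute value. Both terms tend to zero as $t\to\infty$, and therefore $\Psi=0$. It follows that
\[
\int\frac{t^2|F|^2\,d\lambda}{E+t^2}\le C|\Phi_F(t)|\sqrt{t\log t}.
\]
The left hand side tends to $\int|F|^2d\lambda$. The right hand side has lower limit zero, because $|\Phi_F|^2$ is integrable on $\br_+$ by \eqref{hardy} while $1/(t\log t)$ is not integrable at infinity. Thus $F=0$.
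\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:limit}, in cases (S) and (B).]
Let $x_N\to x$ in $\ci$. By Lemma~\ref{upper}, evaluation at $x_N$ is bounded on $\ch_N$ uniformly in $N$. So $K_N(\cdot,x_N)$ is a bounded sequence. Every subsequence then has a further subsequence along which \eqref{strong} holds and $K_N(\cdot,x_N)$ converges locally uniformly, hence weakly, to some $G\in\ch$. The reproducing property of $K_N$ and \eqref{strong} give $\int A_j\overline G\,d\lambda=A_j(x)$ for all $j\ge k$. By Proposition~\ref{complete}, $G=K(\cdot,x)$.

Thus $K_N\to K$ locally uniformly on $\ci\times\ci$. The Laplace functionals of the processes are Fredholm determinants of these kernels, so they converge as well.
\end{proof}

\section{Cumulants}\label{sec:cum}

By Theorem~\ref{th:limit} we may compute with any double scaling sequence. From now on we use the truncated sequence of \ref{truncated}. We fix an arbitrary $\hbar_0$, and constants are uniform for $\hbar\le\hbar_0$. Define
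\[
X(z)=\sum_{i=1}^N\frac{2z}{z^2+E_i}-\varphi_N'(z)+\frac\nu z,\qquad W_n^N=\langle X(z_1)\cdots X(z_n)\rangle_c .
\]

\begin{proposition}\label{apriori}
For $z,z_i\in\cd$,
\[
|W_1^N(z)|\le\frac{C\log(\tau(z)+1/\hbar)}{\delta(z)},\qquad|W_n^N|\le\frac{C_n}{\delta(z_1)\cdots\delta(z_n)}\quad(n\ge2).
\]
\end{proposition}

\begin{proof}
Expanding the logarithm of a Fredholm determinant shows that the joint cumulant of the linear statistics of bounded functions $f_1,\dots,f_n$ is
\begin{equation}\label{trace}
\sum_{l=1}^n\frac{(-1)^{l-1}}l\sum_{(B_1,\dots,B_l)}\Tr(f_{B_1}K_N\cdots f_{B_l}K_N).
\end{equation}
The inner sum is over ordered partitions of $\{1,\dots,n\}$ into non-empty sets, and $f_B=\prod_{i\in B}f_i$. For $n\ge2$ the coefficients add up to zero, as one sees by taking all $f_i=1$.

Take $f_i=2z_i/(z_i^2+E)$. By \eqref{dist}, $\|f_i\|_\infty\le2/\delta(z_i)$. Division of polynomials shows that $(1-K_N)f_iK_N$ has rank at most one, and the same holds for $\bar f_i$. Hence $[K_N,f_i]$ has trace norm at most $2\|f_i\|_\infty$. Moving the projections to the right, we find that each trace in \eqref{trace} differs from $\Tr(f_1\cdots f_nK_N)$ by at most $C_n\prod\|f_i\|_\infty$. This proves the second bound.

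For the first, consider the harmonic function
\[
D(z)=\Big\langle\sum_i\log|\zeta-E_i|\Big\rangle-U_N(\zeta),\qquad z\in\cd.
\]
It satisfies $2\partial_zD=W_1^N-\nu/z$. Fix $z'\in\cd$, put $\zeta'=-z'^2$, and let
\[
\Lambda(\zeta)=\sup_{\deg P\le N}|P(\zeta)|^2\Big/\int|P|^2\frac{e^{-V_N}\,d\lambda}{|\zeta'-E|^2}.
\]
In the inner product of the denominator, the Gram determinant of the polynomials $(E-\zeta)E^j$, $0\le j<N$, is $\Lambda(\zeta)$ times that of $1,E,\dots,E^N$. Heine's formula therefore gives
\[
\Big\langle\prod_i\Big|\frac{\zeta-E_i}{\zeta'-E_i}\Big|^2\Big\rangle=\frac{\Lambda(\zeta)}{\Lambda(\zeta')}.
\]
By \eqref{pointwise}, $\Lambda(\zeta)e^{-2U_N(\zeta)}\le(\tau(z)\tau(z'))^C$. For a lower bound, take $P=Q_{N,S_k}$. Since $|I_j|\ge c\hbar^2$ for $j\le k$, Lemma~\ref{discrete} gives $\Lambda(\zeta')e^{-2U_N(\zeta')}\ge(\tau(z')+1/\hbar)^{-C}$. By Jensen's inequality,
\[
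D(z)-D(z')\le C\log(\tau(z)+\tau(z')+1/\hbar).
\]
The same holds with $z$ and $z'$ exchanged. The gradient estimate for harmonic functions, on the disc of radius $\delta(z)/2$ about $z$, now gives the first bound.
\end{proof}

\begin{proposition}\label{passage}
In the limit process, $Z(\beta)$ has finite moments of all orders. The integral \eqref{Wdef} converges for $z_i>a$ and extends holomorphically to $\cd^n$, where $W_n^N\to W_n$ locally uniformly. For any $\epsilon_i>a$,
\begin{equation}\label{inverse}
\langle\widehat Z(\beta_1)\cdots\widehat Z(\beta_n)\rangle_c=\int_{\Re z_i=\epsilon_i}W_n(z_1,\dots,z_n)\prod_{i=1}^ne^{\beta_iz_i^2}\frac{dz_i}{2\pi i}.
\end{equation}
\end{proposition}

\begin{proof}
For finite $N$, define $\widehat Z$ using $\mu_N$ in place of $\mu$. Then, term by term,
\[
\widehat Z(\beta)=\int_{\Re z=\epsilon}e^{\beta z^2}X(z)\frac{dz}{2\pi i},\qquad X(z)=\int_0^\infty2ze^{-\beta z^2}\widehat Z(\beta)\,d\beta
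\]
for $\epsilon>a$ and $z>a$. Taking $\epsilon=a+\beta^{-1/2}$ in the first formula and using Proposition~\ref{apriori}, we obtain for fixed $\hbar$
\[
|\langle\widehat Z(\beta_1)\cdots\widehat Z(\beta_n)\rangle_c|\le C_n\prod_i(1+|\log\beta_i|)\,e^{(1+a\sqrt{\beta_i})^2}.
\]
In particular each moment of $Z(\beta)$ is bounded uniformly in $N$. The eigenvalues above $T$ contribute at most $e^{-\beta T/2}Z(\beta/2)$ to $Z(\beta)$. So Theorem~\ref{th:limit} implies that the variables $Z(\beta_i)$ converge jointly in law, and that their cumulants converge.

By dominated convergence, $W_n^N$ tends to the integral \eqref{Wdef} for $z_i>a$. Vitali's theorem extends the convergence to $\cd^n$, and dominated convergence gives \eqref{inverse}.
\end{proof}

\section{Topological recursion}\label{sec:TR}

\subsection{Loop equations}
Fix $z_j$ with $\Re z_j>a$ for $j\in J$. Let $\ca$ be the space of holomorphic functions of $\zeta$ on $\bc\setminus\{-z_j^2\}_{j\in J}$. In case (B) we also require them to vanish at $\zeta=0$. In case (S) put $\cs_n^*=\cs_n$. In case (B) put
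\[
\cs_n^*=\cs_n+\delta_{n,3}(b_2^+b_3^-+b_2^-b_3^+)+\frac{z^2}{z^2-a^2}\,r_n(z_J),
\]
where $r_n$ is the contribution of the wall, given by the next lemma.

\begin{lemma}\label{loop}
The function $2\hbar^{-1}h(z)\omega_n(z,z_J)+\cs_n^*(z,z_J)$ extends to an element of $\ca$. In case (B) this holds for some $r_n(z_J)$ with $|r_n|\le C_ne^{-c/\hbar}\prod_j\delta(z_j)^{-1}$.
\end{lemma}

\begin{proof}
First let $N$ be finite, and write $V=V_N$. Define $\ca_N$ in the same way as $\ca$, but with the ray $[R_N,\infty)$ also removed, and write $\equiv$ for congruence modulo $\ca_N$. Put $G(\zeta)=\sum_i(\zeta-E_i)^{-1}$ and $Y=X+h/\hbar$.Since $V(\zeta)=2(\varphi_N-\varphi)(z)$, we have $Y=-2zG+zV'(\zeta)+\nu/z$. Hence
\begin{equation}\label{square}
Y^2-\nu^2/z^2\equiv-4\big(\zeta G^2+\nu G-\zeta V'(\zeta)G\big).
\end{equation}
Multiply the density \eqref{ensemble} by $\exp\sum_js_jX(z_j)$, for small $s_j$, and denote the normalised expectation by $\langle\,\cdot\,\rangle_s$. We integrate by parts along the vector field $\sum_i\xi(E_i)\partial_{E_i}$, where
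\[
\xi(E)=\frac E{\zeta-E}\quad\text{in case (S)},\qquad\xi(E)=\frac\zeta{\zeta-E}\quad\text{in case (B)}.
\]
This is legitimate because $V'$ has only a logarithmic singularity, at $R_N$. The contributions are as follows.
\begin{itemize}
\item The divergence and the Vandermonde factor together give $\zeta G^2$.
\item The factors $E_i^\nu$ give $\nu G$.
\item The potential gives $-\sum_i\xi(E_i)V'(E_i)\equiv-\zeta V'(\zeta)G$.
\item The derivative of $X(z_j)$ is
\[
\partial_{z_j}\sum_i\frac{\xi(E_i)}{z_j^2+E_i}\equiv-\frac{zz_j}{(z^2-z_j^2)^2}\,Y=-\frac14(b_j^--b_j^+)\,Y .
\]
\item The boundary term at $R_N$ is a multiple of $\xi(R_N)$, which lies in $\ca_N$.
\item In case (S) there is no boundary term at $0$, since $\xi(0)=0$ and $\nu>-1$. In case (B) the boundary term at $-a^2$ is $z^2/(z^2-a^2)$ times the one point density $p_s$ at $-a^2$.
\end{itemize}
Put $p_s=0$ in case (S). With \eqref{square} we obtain
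\begin{equation}\label{tilted}
\langle Y^2\rangle_s-\frac{\nu^2}{z^2}+\sum_js_j(b_j^--b_j^+)\langle Y\rangle_s-\frac{4z^2p_s}{z^2-a^2}\equiv0 .
\end{equation}

Write $\langle Y^2\rangle_s$ as the second cumulant plus $\langle Y\rangle_s^2$, take the coefficient of $\prod_{j\in J}s_j$, and substitute $W_2^N(z,z_j)=\omega_2^N+b_j^+$. The result is $2\hbar^{-1}h\omega_n^N+\cs_n^N$, plus the wall term, plus
\[
\delta_{n,1}\frac{h^2}{\hbar^2}+\delta_{n,2}\frac h\hbar(b_2^++b_2^-)+\delta_{n,3}(b_2^+b_3^-+b_2^-b_3^+).
\]
All three terms are even in $z$. The first two lie in $\ca_N$, and so does the third in case (S). This proves the first assertion for finite $N$.

In case (B), the coefficient of $\prod s_j$ in $p_s$ is obtained from \eqref{trace} by letting $f_1$ tend to the delta function at $-a^2$. It is therefore at most $C_nK_N(-a^2,-a^2)\prod_j\delta(z_j)^{-1}$. The proof of \eqref{pointwise} uses only upper bounds for $|z|$ and $1/\Re z$, so it also applies at $z=a$. It gives
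\[
K_N(-a^2,-a^2)\le Ce^{2U(-a^2)}=Ce^{-c/\hbar}.
\]

Finally let $N\to\infty$, along a subsequence for which the wall coefficient converges. The functions in question converge off $\ci$ by Proposition~\ref{passage}. They are locally bounded near $\ci$ by Proposition~\ref{apriori} and Lemma~\ref{submean}. So the limit lies in $\ca$.
\end{proof}

\subsection{The exact recursion}
Define
\[
\Pi_\epsilon F(z_1)=\frac1{2\pi i}\int_{\epsilon-i\infty}^{\epsilon+i\infty}\frac{2z\,F(z)}{z_1^2-z^2}\,dz .
\]

\begin{proposition}\label{exact}
For $a<\epsilon<\min(b,\Re z_1,\dots,\Re z_n)$,
\begin{equation}\label{rec}
\omega_n(z_1,z_J)=-\frac\hbar2\,\Pi_\epsilon\Big(\frac{\cs_n^*}h\Big)(z_1).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\epsilon'>\epsilon$ with $\epsilon'<b$ and $\epsilon'<\Re z_j$ for all $j\in J$. Put $F=\hbar\cs_n^*/2h$. This function is holomorphic near the strip $\epsilon\le\Re z\le\epsilon'$ and decays exponentially in it. By Cauchy's theorem, $\Pi_\epsilon F=F+\Pi_{\epsilon'}F$ inside the strip. Hence the two formulae
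\[
\Psi=\omega_n+\Pi_\epsilon F\quad(\Re z>\epsilon),\qquad\Psi=(\omega_n+F)+\Pi_{\epsilon'}F\quad(\Re z<\epsilon')
\]
agree on their overlap.

In the second formula, $\omega_n+F$ is $\hbar/2h$ times the element of $\ca$ in Lemma~\ref{loop}. It is holomorphic in $\zeta$ throughout the region $\Re z<\epsilon'$: the only zero of $h$ there is a simple zero at $\zeta=0$ in case (B), where elements of $\ca$ vanish. The function $\Pi_{\epsilon'}F$ is even and holomorphic on $|\Re z|<\epsilon'$. So $\Psi$ is an entire function of $\zeta$.

Using the first formula for $\Re z\ge(\epsilon+\epsilon')/2$ and the second elsewhere, Proposition~\ref{apriori} shows that $\Psi$ is tempered. It also shows that $\Psi\to0$ as $z\to+\infty$. By Lemma~\ref{submean}, $\Psi=0$.
\end{proof}

Propositions~\ref{passage} and \ref{exact}, in case (S), prove Theorem~\ref{th:exact}.

\subsection{The genus expansion}
We recall the volume recursions, which are the only input from the geometry of moduli spaces. In case (S) put $V_{g,n}=\sum_ms^mV^{(m)}_{g,n}/m!$, and in case (B) put $V_{g,n}=V^{WP}_{g,n}$. Volumes of unstable type are set equal to zero. Define
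\[
\omega_{g,n}(z_1,\dots,z_n)=\int_{\br_+^n}V_{g,n}\prod_{i=1}^ne^{-z_iL_i}L_i\,dL_i .
\]
Each coefficient in $s$ is a polynomial in the $z_i^{-2}$. Let
\begin{align*}
\cs_{g,n}={}&\omega_{g-1,n+1}(z,z,z_J)+\sum_{\substack{g_1+g_2=g\\I\sqcup I'=J}}\omega_{g_1,|I|+1}(z,z_I)\,\omega_{g_2,|I'|+1}(z,z_{I'})\\
&+\sum_{j\in J}(b_j^++b_j^-)\,\omega_{g,n-1}(z,z_{J\setminus j}),
\end{align*}
and write $[\,\cdot\,]_0$ for the principal part at $z=0$.

\begin{thm}[\cite{Nor,AN,Mir,EO}]\label{volumes}
In case (S),
\[
\omega_{g,n}(z,z_J)=\Big[\frac{\cs_{g,n}}{2\cos2\pi z}\Big]_0+\delta_{n,1}\frac{4s^2\delta_{g,0}+\delta_{g,1}}{8z^2}.
\]
In case (B),
\[
\omega_{g,n}(z,z_J)=\Big[\frac\pi{z\sin2\pi z}\Big(\cs_{g,n}+\frac{\delta_{g,1}\delta_{n,1}}{4z^2}+\delta_{g,0}\delta_{n,3}(b_2^+b_3^-+b_2^-b_3^+)\Big)\Big]_0 .
\]
\end{thm}

For $s=0$, the first formula is the Laplace transform of \cite[Theorem 2]{Nor}, computed in \cite[Section 6]{Nor}. For general $s$ the recursion has the same kernels and one additional initial term, by \cite{AN}; we use the normalisation of \cite[Theorem 2]{Nor2}. The second formula uses the convention $V^{WP}_{1,1}=(L^2+4\pi^2)/48$.

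\begin{proof}[\bf Proof of Theorem~\ref{th:genus} and of the expansion in Theorem~\ref{th:bosonic}.]
Let $F$ be even and meromorphic near the strip $|\Re z|\le\epsilon$, with its only pole at $0$, and suppose that it decays exponentially in the strip. By symmetry, $\Pi_\epsilon F(z_1)$ is half the residue of the integrand at $0$. This equals $[F]_0(z_1)$. Define formal power series
\[
\omega_n^\circ=\sum_g(-\hbar)^{2g-2+n}\omega_{g,n}\big|_{s=i\nu\hbar}\ \text{ in case (S)},\qquad\omega_n^\circ=\sum_g\hbar^{2g-2+n}\omega_{g,n}\ \text{ in case (B)}.
\]
They contain only positive powers of $\hbar$. Theorem~\ref{volumes} says that they solve \eqref{rec}, with $r_n=0$, order by order.

Say that a function of $z_1,\dots,z_n$ is $O(\hbar^\gamma)$ if, for every $\epsilon>a$, it is bounded by $C\hbar^\gamma\prod(1+|z_i|)^C$ on the region $\Re z_i\ge\epsilon$. The operator $\Pi(\,\cdot\,/h)$ in \eqref{rec} preserves this notion, also in the presence of the factors $b_j^\pm$. Indeed, given $\epsilon$, we may integrate over a line $\Re z=\epsilon_0$ with $a<\epsilon_0<\min(\epsilon,b)$. On this line the kernel of $\Pi$ and the $b_j^\pm$ are bounded, and $1/h$ decays exponentially.

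By Proposition~\ref{apriori}, $\omega_n=O(\hbar^{-1/4})$ for every $n$. Then \eqref{rec} gives $\omega_n=O(\hbar^{1/2})$ for every $n$. Suppose that, for some $q\ge0$ and every $n$, the function $\omega_n$ equals the truncation of $\omega_n^\circ$ at order $\hbar^q$ up to $O(\hbar^{q+1/2})$. Substitute this into the right hand side of \eqref{rec}. The wall term is exponentially small, so we obtain the same statement for $q+1$.

By induction, $\omega_n^\circ$ is the asymptotic expansion of $\omega_n$, with remainders of polynomial growth. We may therefore insert it in \eqref{inverse}. The stated expansions follow from
\[
\int_{\Re z=\epsilon}e^{\beta z^2-zL}\frac{dz}{2\pi i}=\frac{e^{-L^2/4\beta}}{2\sqrt{\pi\beta}},\qquad\frac1{(z_1+z_2)^2}=\int_0^\infty e^{-(z_1+z_2)L}L\,dL,
\]
and from the Gaussian integral $\int_0^\infty e^{-\beta E}\rho\,dE$.
\end{proof}

For example, the first step of the iteration in case (S) gives $\omega_1=-\hbar(1-4\nu^2)/8z^2+\cdots$, and so
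\[
\langle Z(\beta)\rangle=\frac{e^{\pi^2/\beta}}{2\hbar\sqrt{\pi\beta}}-\frac\nu2-\hbar\,\frac{1-4\nu^2}8\sqrt{\frac\beta\pi}+O(\hbar^3).
\]
The coefficient of $\hbar$ combines $V^\Theta_{1,1}=\frac18$ with the volume $V^{(2)}_{0,1}=1$ of the disc with two Ramond punctures.

\section{The spectral form factor}\label{sec:sff}

We deduce the sine kernel from the mean density by an extremal argument, in the spirit of \cite{Lub,ALS}. Put $k_\hbar(E)=\hbar E^\nu K(E,E)$.

\begin{proof}[\bf Proof of Theorem~\ref{th:plateau}, in cases (S) and (B).]
Fix $E>0$. For $F\in\ch$ of norm one, put
\[
\widetilde F(v)=\hbar^{1/2}(E+\hbar v)^{\nu/2}F(E+\hbar v).
\]
By \eqref{hardy},
\[
|\widetilde F(v)|^2\le\frac{e^{2U(E+\hbar v)}}{2\pi|\Im v|},
\]
and $U(E+\hbar v)\to\pi\rho_0(E)|\Im v|$ as $\hbar\to0$, locally uniformly in $v$ and $E$. By Lemma~\ref{submean}, the functions $\widetilde F$ form a normal family. Each limit has exponential type at most $\pi\rho_0(E)$ and norm at most one in $L^2(\br)$. In this Paley-Wiener space, a function of norm at most one has squared modulus at most $\rho_0(E)$ at the origin. Equality holds only for unimodular multiples of
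\[
e_E(v)=\frac{\sin(\pi\rho_0(E)v)}{\pi\sqrt{\rho_0(E)}\,v}.
\]
Now $k_\hbar(E)=\sup_F|\widetilde F(0)|^2$, and the supremum is attained at $F_E=K(\cdot,E)/\sqrt{K(E,E)}$. Thus $k_\hbar$ is locally uniformly bounded on $(0,\infty)$, and $\limsup k_\hbar\le\rho_0$.

By the leading term of the genus expansion, $\int e^{-\beta E}k_\hbar\,dE\to\int e^{-\beta E}\rho_0\,dE$ for every $\beta>0$. So the finite measures $e^{-\beta E}k_\hbar\,dE$ converge weakly to $e^{-\beta E}\rho_0\,dE$. Together with the upper bound, this gives
\begin{equation}\label{L1}
k_\hbar\to\rho_0\quad\text{in }L^1(\ci,e^{-\beta E}dE),
\end{equation}
where $\rho_0=0$ on the negative axis.

Any sequence $\hbar\to0$ therefore has a subsequence along which $k_\hbar(E)\to\rho_0(E)$ for almost every $E>0$. For such $E$, the equality case above shows that $\widetilde F_E\to e_E$ locally uniformly. Both functions have norm one, so $|\widetilde F_E|^2\to e_E^2$ in $L^1(\br)$.

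The covariance formula for a determinantal process gives
\begin{align*}
&\hbar\,\big\langle Z(\beta+it/\hbar)Z(\beta-it/\hbar)\big\rangle_c\\
&\qquad=\int_\ci e^{-\beta E}k_\hbar(E)\Big(e^{-\beta E}-\int_{E+\hbar v\in\ci}e^{-\beta(E+\hbar v)}e^{itv}|\widetilde F_E(v)|^2dv\Big)dE .
\end{align*}
The bracket is uniformly bounded. Since $\int e^{itv}e_E^2\,dv=\max(0,1-|t|/2\pi\rho_0(E))$, it converges for almost every $E>0$ to $e^{-\beta E}\min(1,|t|/2\pi\rho_0(E))$. With \eqref{L1} this gives the stated limit along the subsequence, and hence as $\hbar\to0$.
\end{proof}

This also completes the proof of Theorem~\ref{th:bosonic}.

\section{Conclusion}

The super Weil-Petersson volumes are the asymptotic coefficients of one explicit point process, which is the common limit of all double scaling sequences. The recursion between the volumes is the formal expansion of an integral equation that this process satisfies exactly.

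We have not shown that the equation of Theorem~\ref{th:exact}, together with some positivity condition, characterises the process. We have also not identified $K$ with the kernel built from the infinite order string equation of \cite{Joh2}, or treated the complex contours of \cite{SSS}. The models with time reversal symmetry in \cite{SW} are not determinantal, and would need a replacement for the Hilbert space argument of Section~\ref{sec:limit}.

\end{document}
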